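\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[left=1.2in,right=1.2in,top=1in,bottom=1in]{geometry}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\trdeg}{trdeg}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\sslash}{\mathbin{/\mkern-6mu/}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Xt}{\widetilde{X}}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
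\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{High energy harmonic maps and the Hitchin WKB problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed Riemann surface of genus $g\geq 2$ and let $G$ be a simply connected complex semisimple group. We study representations of $\pi_1(X)$ into $G$ whose Higgs fields go to infinity in a generic direction of the Hitchin base. We prove that the logarithm of the modulus of any nonzero trace function is a rational combination of periods of the spectral data, up to a constant and an exponentially small error, uniformly over the Hitchin fibers. The rescaled harmonic maps converge to a harmonic map into a building which depends only on the direction, and this is the only equivariant harmonic map to a Bruhat--Tits building, in residue characteristic zero, with these spectral data. This confirms, for almost every direction, a prediction of Katzarkov, Noll, Pandit and Simpson. For every direction with smooth cameral cover, we find a harmonic map whose length spectrum dominates that of all the others.
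\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $X$ be a closed Riemann surface of genus $g\geq2$ with fundamental group $\Gamma$, and let $G$ be a simply connected complex semisimple group. The character variety $M=\Hom(\Gamma,G)\sslash G$ is an affine variety, defined over $\Q$, of dimension $N=(2g-2)\dim G$. A point of $M$ is a reductive representation $\rho$, and it comes with an equivariant harmonic map $h_\rho$ from $\Xt$ to the symmetric space of $G$. Applying the invariant polynomials to the Higgs field of $h_\rho$ gives the Hitchin map
$$H:M\to\cA=\bigoplus_j H^0(X,K_X^{d_j}).$$
We write $t\cdot\phi$ for the point obtained from $\phi\in\cA$ by scaling the Higgs field by $t$. The \emph{Hitchin WKB problem} asks how $\rho$ grows when $H(\rho)$ goes to infinity along a ray $t\cdot\phi$.

In rank one the answer is given by trees. Wolf \cite{W89,W95} showed that for Fuchsian representations the rescaled harmonic maps converge to the projection onto the leaf space of the Hopf differential. Daskalopoulos, Dostoglou and Wentworth \cite{DDW} showed that for $\SL(2,\C)$ the limit is a folding of this projection. For maximal representations into $\mathrm{PSL}(2,\R)\times\mathrm{PSL}(2,\R)$, Ouyang \cite{Ouy} proved that the equivariant minimal surfaces converge to the core of a product of two trees. In each case the limit can be read from the holomorphic differentials.

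In higher rank the limits are actions on Euclidean buildings \cite{Par12}, and there is no leaf space. Katzarkov, Noll, Pandit and Simpson \cite{KNPS1,KNPS2} conjectured that the spectral data nevertheless determine a universal harmonic map to a building, and that this map governs both the Hitchin WKB problem and its Riemann--Hilbert counterpart \cite{Sim91}. The spectral networks of Gaiotto, Moore and Neitzke \cite{GMN} predict in addition that the growth rates are periods of the spectral curve; see \cite{Kuw} for the existence of such networks. The local theory is well understood, by work of Collier--Li \cite{CL}, Mochizuki \cite{Moc} and Sagman--Smillie \cite{SS}. It gives the growth of parallel transport along paths on which the real parts of the eigenvalues keep their order. Results for all closed curves have been obtained in rank two along special rays of Hitchin components, by Loftin--Tamburelli--Wolf \cite{LTW} and Reid \cite{Rei} for cubic differentials and by Ma \cite{Ma} for quartic differentials. The obstacle in general is that the holonomy of a closed curve is a long product of matrices, in which exponentially small entries compete with exponentially large ones.

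This paper treats all groups $G$, all Higgs bundles, and almost all directions. Fix a maximal torus $T$ with Lie algebra $\ft$ and Weyl group $W$. A point $\phi\in\cA$ amounts to a multivalued holomorphic $1$-form $\lambda$ with values in $\ft$, defined up to $W$, which records the eigenvalues of the Higgs field. A \emph{period} of $\phi$ is a real number
$$\Re\oint_c\mu(\lambda),$$
where $\mu$ is a character of $T$ and $c$ is a loop in $X$ along which the chosen branch of $\lambda$ returns to itself. We call $\phi$ \emph{irreducible} if $\mu(\lambda)$ is single-valued on $X$ only for $\mu=0$. We call $\phi$ \emph{generic} if it is irreducible and its periods span a $\Q$-vector space of dimension at least $N$. Almost every $\phi$ is generic (Lemma \ref{lem:abundance}).

Our first result concerns the ring $\Q[M]$ of regular functions on $M$, which contains the trace of every $\gamma\in\Gamma$ in every representation of $G$.

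\begin{thmx}\label{thm:A}
Let $\phi$ be generic and let $f\in\Q[M]$ be nonzero. There are a neighborhood $U$ of $\phi$, a rational linear combination $P$ of periods, and constants $C\in\R$ and $\epsilon>0$ such that
$$\log|f(\rho)|=P(H(\rho))+C+O(e^{-\epsilon t})\qquad(t\to\infty),$$
uniformly over all $\rho\in M$ with $H(\rho)\in t\cdot U$.
\end{thmx}

Here the periods are continued from $\phi$ to $t\cdot U$ along fixed loops, so that $P(t\cdot\psi)=tP(\psi)$. For each $f$, the formula thus holds on an open set of directions of full measure. Its right hand side depends only on the spectral data, and not on the Higgs bundle.

The second result is the geometric statement behind this formula. A \emph{$\phi$-map} is an equivariant map from $\Xt$ to the Bruhat--Tits building of $G$ over a valued field of residue characteristic zero which, away from a discrete set, locally takes values in an apartment and has differential $\Re\lambda$. Two such maps are \emph{equivalent} if they are conjugate over a common extension field (Definition \ref{def:phimap}). We write $d$ for the Weyl chamber valued distance.

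\begin{thmx}\label{thm:B}
Let $\phi$ be generic. Up to equivalence there is exactly one $\phi$-map $h_\phi$. If $t_k\to\infty$ and $t_k^{-1}\cdot H(\rho_k)\to\phi$, then
$$\frac1{t_k}\,d\big(h_{\rho_k}(x),h_{\rho_k}(y)\big)\longrightarrow d\big(h_\phi(x),h_\phi(y)\big)\qquad\text{for all }x,y\in\Xt.$$
\end{thmx}

In particular, the convex hull of the image of $h_\phi$ embeds equivariantly and isometrically in the target of every $\phi$-map. It plays the role of the leaf space in rank one and of the core in \cite{Ouy}. In Section \ref{sec:app} we show that it also governs the Riemann--Hilbert WKB problem for $\SL(n,\C)$, and that all the sequences in Theorem \ref{thm:B} converge to one point of Parreau's boundary.

For special directions cancellations do occur, and Theorems \ref{thm:A} and \ref{thm:B} can fail. Already in rank one the leaf space is then only the largest of the possible limits. Our third result extends this to all groups. Let $\cA^\circ\subset\cA$ be the Zariski open set where the discriminant has simple zeros, so that the cameral cover is smooth.

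\begin{thmx}\label{thm:C}
Let $\phi\in\cA^\circ$. There is a $\phi$-map, unique up to equivalence, whose representation $\rho_\phi$ satisfies
$$|f(\rho)|\leq|f(\rho_\phi)|\qquad\text{for all }f\in\Q[M],$$
whenever $\rho$ is the representation of a $\phi$-map. If $t_k\to\infty$ and $t_k^{-1}\cdot H(\rho_k)\to\phi$, then $\limsup t_k^{-1}\log|f(\rho_k)|\leq\log|f(\rho_\phi)|$, and there is one such sequence along which the limit exists and equals $\log|f(\rho_\phi)|$ for every $f$.
\end{thmx}

The proofs never multiply matrices along a curve. We show that the periods of a $\phi$-map lie in the divisible hull of the value group of its trace field. This field has transcendence degree at most $N$, so for generic $\phi$ the periods span its values. Every possible growth rate therefore lies in a countable set. On the other hand, the possible growth rates form an interval, because the Hitchin fibers are connected. Hence there is only one. Theorem \ref{thm:C} is deduced from the generic case by the Harnack inequality for the Ricci-flat metric on $M$.

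The use of transcendence degree to bound the rank of a length function goes back to Morgan and Shalen \cite{MS}. The argument is guided by the expectation, from \cite{KS} and \cite{GMN}, that at infinity the Hitchin map is a non-archimedean torus fibration. The estimates of Section \ref{sec:limits} are essentially those of \cite{Sim90,Moc,SS}.

We remark that these results do not prove the conjectures of \cite{KNPS1} in full. We consider only buildings which come from fields. For non-generic $\phi\in\cA^\circ$ we obtain a domination of length spectra and not a folding map. We also do not identify the combination $P$ in terms of a spectral network.

\section{Geometric preliminaries}

\subsection{Higgs bundles and the Hitchin map}
We normalize the Higgs field $\Phi$ of a harmonic metric $h$ so that the flat connection is
$$\nabla=\nabla_h+\tfrac12(\Phi+\Phi^*).$$
The non-abelian Hodge correspondence identifies $M$ with a moduli space of $G$-Higgs bundles. Let $s_t:M\to M$ be the homeomorphism $(E,\Phi)\mapsto(E,t\Phi)$, so that $H\circ s_t=t\cdot H$. We use the following standard facts.

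\begin{thm}[\cite{Hit1,Hit2,Sim92,Sim94,Fal,DP}]\label{thm:hitchin}
\leavevmode
\begin{enumerate}[(i)]
\item The map $H$ is proper. If $t\geq1$ and $t^{-1}\cdot H(\rho)$ stays in a bounded set, then $\sup_X|\Phi|=O(t)$.
\item For $\phi\in\cA^\circ$, the cameral cover, on which $\lambda$ is single-valued, is smooth and connected, with Galois group $W$.
\item The set $M^\circ=H^{-1}(\cA^\circ)$ is dense in $M$ and consists of smooth points. The $L^2$-metric on it is hyperk\"ahler. For one complex structure $J$, regular functions on $M$ are holomorphic. For another complex structure $I$, with K\"ahler form $\omega_I$ and holomorphic symplectic form $\Omega$, the map $H:M^\circ\to\cA^\circ$ is a holomorphic submersion with compact connected Lagrangian fibers. Moreover $s_t$ is $I$-holomorphic and $s_t^*\Omega=t\Omega$.
\end{enumerate}
\end{thm}

It follows from (iii) that $M$ is irreducible, that $H$ is onto, and that $H^{-1}(U)$ is connected for every connected open set $U\subset\cA$. The real dimension of $\cA$ is $N$.

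\begin{lem}\label{lem:abundance}
Every $\phi\in\cA^\circ$ is irreducible. The generic points form a residual set of full measure in $\cA$.
\end{lem}

\begin{proof}
Let $\phi\in\cA^\circ$. The characters $\mu$ with $\mu(\lambda)\equiv0$ span a $W$-invariant subspace containing no root, so there are none except $0$. If $\mu(\lambda)$ is single-valued, then $\mu$ is therefore $W$-invariant, and hence zero.

Now vary $\phi$ in a direction $\dot\phi$. Near a zero of the discriminant we have $\lambda=\lambda'+\alpha^\vee\sqrt{q(z)}\,dz$, where $\alpha$ is a root, $\lambda'$ is holomorphic in $z$, and $q$ has a simple zero. The variation $\dot q\,dz/(2\sqrt q)$ is holomorphic in $\sqrt z$. So each $\mu(\dot\lambda)$ is a holomorphic $1$-form on the compact cameral cover. If all periods are stationary, these forms have no real periods and vanish, so that $\dot\phi=0$. Hence near each point of $\cA^\circ$ some $N$ periods form real-analytic coordinates, and every point whose coordinates are $\Q$-independent is generic.
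\end{proof}

\subsection{Valued fields}
By a \emph{valued field} we mean an algebraically closed field $K$ with a non-archimedean absolute value which is trivial on $\Q$ and takes all positive real values. We denote by $\cO$, $\fm$ and $\kappa$ its valuation ring, maximal ideal and residue field. Any field with a non-archimedean absolute value trivial on $\Q$ embeds isometrically in a valued field. We need three facts.

\begin{enumerate}
\item[(V1)] \emph{Amalgamation} (see \cite{Ber}). Given isometric embeddings of a field $k$ in valued fields $K_1$ and $K_2$, there are a valued field $L$ and isometric embeddings $K_i\to L$ which agree on $k$.
\item[(V2)] \emph{Abhyankar's inequality} \cite{Ab}. If $k\subset K$ has residue field $\kappa_k$, then
$$\dim_\Q\big(\Q\otimes\log|k^\times|\big)+\trdeg_\Q\kappa_k\leq\trdeg_\Q k.$$
\item[(V3)] \emph{Approximation} (\cite[\S I.2]{MS}, \cite{Jon}). If $Y$ is an affine variety over $\Q$ and $y\in Y(K)$, there are $y_k\in Y(\C)$ and $t_k\to\infty$ with $t_k^{-1}\log|f(y_k)|\to\log|f(y)|$ for all $f\in\Q[Y]$.
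\end{enumerate}

\subsection{Buildings}
We take $G$ and $T$ to be split over $\Q$. Let $\fa\subset\ft$ be the real span of the cocharacters, with Weyl chamber $\fa^+$. For $a\in\fa$, let $\tau^a\in T(K)$ be an element with $|\mu(\tau^a)|=e^{\mu(a)}$ for all characters $\mu$. It is unique modulo $T(\cO)$. The building of $G$ over $K$ is $\cB(K)=G(K)/G(\cO)$; see \cite{BT}. By the Cartan decomposition, any two points may be written $gG(\cO)$ and $g\tau^aG(\cO)$ for a unique $a\in\fa^+$, which is their distance $d$. The Euclidean norm of $d$ is a metric. If $K\subset L$, then $\cB(K)$ is a convex subset of $\cB(L)$.

Let $V=\bigoplus V_\mu$ be a representation of $G$ over $\Q$, and put $m_\mu=\dim V_\mu$. Give $V(K)$ the sup norm in a basis of weight vectors. A point $p=gG(\cO)$ then defines a norm $\|v\|_p=\|g^{-1}v\|$, and this norm determines $p$ when $V$ is faithful. If $p=g\tau^aG(\cO)$ and $v_\mu\in V_\mu(K)$, then
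\begin{equation}\label{eq:norm}
\Big\|g\sum v_\mu\Big\|_p=\max_\mu\, e^{-\mu(a)}\|v_\mu\|.
\end{equation}

\subsection{Harmonic maps to buildings}
Let $\rho:\Gamma\to G(K)$ be a representation and $h:\Xt\to\cB(K)$ a continuous $\rho$-equivariant map. An \emph{exceptional set} is the preimage in $\Xt$ of a finite subset of $X$.

\begin{defn}\label{def:phimap}
The map $h$ is \emph{locally flat} if for every $V$, near every point outside some exceptional set, there are a basis $e_i$ of $V(K)$ and harmonic functions $u_i$ with
$$\Big\|\sum c_ie_i\Big\|_{h(x)}=\max_i|c_i|\,e^{u_i(x)}.$$
For irreducible $\phi$, the pair $(\rho,h)$ is a \emph{$\phi$-map} if near every point outside some exceptional set
$$h(x)=g\tau^{w(x)}G(\cO),\qquad dw=\Re\lambda,$$
for some $g\in G(K)$ and some branch $\lambda$ of $\phi$. We call $(g,w)$ a \emph{chart}. Two $\phi$-maps are \emph{equivalent} if, after their fields are embedded isometrically in a valued field $L$, they differ by an element of $G(L)$.
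\end{defn}

The definition of a $\phi$-map follows \cite{KNPS1}. Both notions are preserved by field extension, and a $\phi$-map is locally flat by \eqref{eq:norm}. We may change the branch of a chart by multiplying $g$ by an element of the normalizer of $T$ in $G(\Q)$.

If $h$ is locally flat and $v\neq0$, then $\log\|v\|_{h(x)}$ is continuous, and outside an exceptional set it is locally a maximum of harmonic functions. It is therefore subharmonic on all of $\Xt$. We shall also use the following observation: for irreducible $\phi$ and $\mu\neq\nu$, the harmonic function $\mu(w)-\nu(w)$ is nonconstant in every chart.

\section{Limits of high energy harmonic maps}\label{sec:limits}

We say that $(\rho_k,t_k)$ \emph{tends to} $\phi$ if $\rho_k\in M$, $t_k\to\infty$ and $t_k^{-1}\cdot H(\rho_k)\to\phi$. In this section we fix such a sequence, with $\phi\in\cA$ arbitrary, and show that it gives rise to a locally flat map. We often drop the index $k$.

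\subsection{Decoupling}
Fix a representation $V$, and let $E$ be the associated flat bundle with its harmonic metric. Outside a finite subset of $X$, the distinct eigenvalues $a_1\,dz,\dots,a_r\,dz$ of $\phi$ in $V$ are locally single-valued and differ at every point. Take a coordinate disk whose closure avoids this set, and write $\Phi=tA\,dz$. The eigenvalues of $A$ cluster around the $a_j$. Let $\pi_j$ be the corresponding holomorphic spectral projections, with images $E_j$, and let
$$\nabla^0=\sum_j\pi_j\circ\nabla\circ\pi_j$$
be the block diagonal part of $\nabla$.

\begin{lem}\label{lem:decouple}
On any smaller disk, the $\pi_j$ are bounded and $\nabla-\nabla^0=O(e^{-\epsilon t})$ for some $\epsilon>0$. The constants are uniform for $t^{-1}\cdot H(\rho)$ near $\phi$. Moreover $(A-a_j)\pi_j\to0$ uniformly.
\end{lem}

\begin{proof}
We shrink the disk and decrease $\epsilon$ as needed. For a holomorphic endomorphism $s$ commuting with $A$, Hitchin's equation gives the Bochner inequality
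\begin{equation}\label{eq:bochner}
\Delta|s|^2\geq c\,\big(|\nabla_hs|^2+t^2|[A^*,s]|^2\big).
\end{equation}
By Theorem \ref{thm:hitchin}, $A$ is bounded. So is $\pi_j$, being a contour integral of the resolvent. In the splitting $E_j\oplus E_j^\perp$ write
$$\pi_j=\begin{pmatrix}1&B\\0&0\end{pmatrix},\qquad A=\begin{pmatrix}A_1&*\\0&A_2\end{pmatrix}.$$
The lower left entry of $[A,\pi_j^*]$ is $A_2B^*-B^*A_1$. The spectra of $A_1$ and $A_2$ are a definite distance apart, so this entry has norm at least $c|B|$. Since $|\pi_j|^2=\operatorname{rank}E_j+|B|^2$, we obtain $\Delta|B|^2\geq ct^2|B|^2$ from \eqref{eq:bochner}. Comparison with $\cosh(\epsilon t x)+\cosh(\epsilon t y)$, where $z=x+iy$, gives $B=O(e^{-\epsilon t})$.

Hence $\pi_j-\pi_j^*$ and $[A^*,\pi_j]$ are exponentially small. Integrating \eqref{eq:bochner} against a cutoff function shows that $\nabla_h\pi_j$ is exponentially small in $L^2$. Its $\bar\partial$-derivative is a constant multiple of $t^2[A,[A^*,\pi_j]]$, which is exponentially small pointwise. As the curvature of $\nabla_h$ is $O(t^2)$, the interior estimate on disks of radius $1/t$ bounds $\nabla_h\pi_j$ pointwise as well. Thus the covariant derivative $\nabla\pi_j$ is exponentially small, and so is $\nabla-\nabla^0=\sum(\nabla\pi_j)\pi_j$.

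For the last statement, integrate \eqref{eq:bochner} with $s=A$ against a cutoff function. This shows that $[A^*,A]\to0$ in $L^2$. Let $\hat a_j$ be the average eigenvalue of $A$ on $E_j$. The holomorphic endomorphism $s=A-\sum\hat a_j\pi_j$ is bounded, and by compactness it is small wherever $A$ is nearly normal. So $s\to0$ in $L^2$. Since $|s|^2$ is subharmonic by \eqref{eq:bochner}, the convergence is locally uniform.
\end{proof}

We record two consequences. First, a $\nabla^0$-parallel section $\sigma$ of $E_j$ along a path satisfies
\begin{equation}\label{eq:growth}
d\log|\sigma|=-\frac{\Re\langle\Phi\sigma,\sigma\rangle}{|\sigma|^2}+O(e^{-\epsilon t})=-t\Re(a_j\,dz)+o(t).
\end{equation}
Second, let $\cP$ and $\cP^0$ be the parallel transports of $\nabla$ and $\nabla^0$ along a path of length at most $\ell$. They and their inverses have norm $e^{O(\ell t)}$. If $\ell$ is small enough, independently of $t$, Duhamel's formula therefore gives
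\begin{equation}\label{eq:duhamel}
\cP=\cP^0(1+R)=(1+R')\cP^0,\qquad R,R'=O(e^{-\epsilon t/2}).
\end{equation}

\subsection{The limiting map}
Fix a nonprincipal ultrafilter $\omega$. For a sequence $z=(z_k)$ of complex numbers put $|z|=\exp\lim_\omega t_k^{-1}\log|z_k|$. The sequences with $|z|<\infty$, modulo those with $|z|=0$, form a valued field $K_\omega$, the Robinson field.

Let $G_c\subset G$ be the standard maximal compact subgroup. Conjugate $\rho_k$ so that $h_{\rho_k}$ takes a fixed point of $\Xt$ to the base point of $G/G_c$, and write $h_{\rho_k}(x)=g_k(x)G_c$. These maps are $O(t_k)$-Lipschitz. So the sequences $\rho_k(\gamma)$ and $g_k(x)$ define elements of $G(K_\omega)$, while sequences in $G_c$ define elements of $G(\cO)$. We obtain a representation $\rho:\Gamma\to G(K_\omega)$ and a Lipschitz equivariant map $h:\Xt\to\cB(K_\omega)$, which we call a \emph{limit} of the sequence. By construction
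\begin{equation}\label{eq:limit}
\begin{gathered}
\log|f(\rho)|=\lim_\omega t_k^{-1}\log|f(\rho_k)|,\qquad
\log\|v\|_{h(x)}=\lim_\omega t_k^{-1}\log|v_k|_{h_{\rho_k}(x)},\\
d(h(x),h(y))=\lim_\omega t_k^{-1}d(h_{\rho_k}(x),h_{\rho_k}(y)).
\end{gathered}
\end{equation}

\begin{prop}\label{prop:limit}
The map $h$ is locally flat, and the forms $-du_i$ are the real parts of the eigenvalues of $\phi$ in $V$. If $\phi$ is irreducible, then $(\rho,h)$ is a $\phi$-map.
\end{prop}

\begin{proof}
Let $z_0$ be the center of a disk as in Lemma \ref{lem:decouple}. Choose a basis of the fiber at $z_0$ whose vectors $e_i$ lie in the spaces $E_{j(i)}$ and which is within bounded distance of an orthonormal basis. Extend it to a flat frame. The $\pi_j$ are bounded, so \eqref{eq:growth} and \eqref{eq:duhamel} give
$$\Big|\sum c_ie_i\Big|_z=\max_i|c_i|\exp\Big(-t\Re\int_{z_0}^za_{j(i)}\,dz+o(t)\Big)$$
for $|z-z_0|\leq\ell$, uniformly in the $c_i$. This proves the first statement.

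Let $\phi$ be irreducible and $V$ faithful. Then distinct weights give distinct eigenvalues $\mu(\lambda)$, and $\lambda$ is regular on the disk. In a unitary $G$-frame at $z_0$, the element $A(z_0)\in\mathfrak g$ is bounded and its invariants converge to those of a regular semisimple element. It is therefore conjugated into $\ft$ by a bounded element of $G$. So we may take the basis $e_i$ to be the image of the weight basis under a $G$-frame $g_k$. By \eqref{eq:norm}, the pair $g=(g_k)$, $w=\Re\int_{z_0}^z\lambda$ is a chart.
\end{proof}

\section{Uniqueness and abelian holonomy}

Throughout this section $\phi$ is irreducible. We show that a $\phi$-map is determined by its representation, and that its periods can be seen in the trace field.

\subsection{Abelian holonomy}
Let $(\rho,h)$ be a $\phi$-map and $V$ a representation of $G$.

\begin{lem}\label{lem:transition}
Let $(g,w)$ and $(g',w')$ be charts near $x$ with $dw=dw'$. Then the reduction modulo $\fm$ of $u(x)=\tau^{-w'(x)}g'^{-1}g\,\tau^{w(x)}\in G(\cO)$ preserves each weight space of $V$.
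\end{lem}

\begin{proof}
The block of $u(y)$ from $V_\nu$ to $V_\mu$ has norm $C_{\mu\nu}\exp(\nu(w(y))-\mu(w'(y)))$, and this is at most $1$ for all $y$ near $x$. If $\mu\neq\nu$, the exponent is a nonconstant harmonic function, which has no local maximum. So the norm is less than $1$ at $x$.
\end{proof}

Let $b_\mu(g',g)$ be the determinant of the block of $g'^{-1}g$ from $V_\mu$ to itself. By the lemma, $\log|b_\mu(g',g)|=m_\mu\,\mu(w'-w)$, and for three such charts
$$b_\mu(g'',g)\in b_\mu(g'',g')\,b_\mu(g',g)\,(1+\fm).$$
Let $c$ be a loop which avoids the image of the exceptional set and along which a branch $\lambda$ returns to itself. Cover a lift of $c$ by consecutive charts $(g_0,w_0),\dots,(g_n,w_n)$ for this branch, the last being the translate of the first by the deck transformation. The cocycle relation shows that
$$\hol_\mu(c)=\prod_ib_\mu(g_{i+1},g_i)\in K^\times/(1+\fm)$$
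does not depend on the charts. It is unchanged by conjugation and is compatible with field extension. Summing the absolute values gives
\begin{equation}\label{eq:hol}
\log|\hol_\mu(c)|=-m_\mu\Re\oint_c\mu(\lambda).
\end{equation}

This invariant has a counterpart at finite energy. Take $V$ faithful, and take $c$ to avoid the points where two of the eigenvalues $\mu(\lambda)$ agree. If $t$ is large and $t^{-1}\cdot H(\rho)$ is near $\phi$, then along $c$ the Higgs field of the complex representation $\rho$ is regular semisimple. It acts on an eigenbundle $E_\mu$ by the scalar $\mu(\lambda_\rho)$, where $\lambda_\rho$ is the branch of $H(\rho)$ near $t\lambda$. Let $Z_{\mu,c}(\rho)\in\C^\times$ be the determinant of the holonomy of $\nabla^0$ on $E_\mu$ along $c$.

\begin{lem}\label{lem:finite}
Uniformly for $t^{-1}\cdot H(\rho)$ near $\phi$,
$$\log|Z_{\mu,c}(\rho)|=-m_\mu\Re\oint_c\mu(\lambda_\rho)+O(e^{-\epsilon t}).$$
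For a limit of a sequence $(\rho_k,t_k)$ tending to $\phi$, the sequence $Z_{\mu,c}(\rho_k)$ represents $\hol_\mu(c)$.
\end{lem}

\begin{proof}
The first statement is the first equality in \eqref{eq:growth}. For the second, use the charts of Proposition \ref{prop:limit}, centered at closely spaced points $z_i$ of the lift of $c$. Then $g_{i+1}^{-1}g_i$ is the matrix of the parallel transport $\cP$ from $z_i$ to $z_{i+1}$, in frames adapted to the eigenspaces. By \eqref{eq:duhamel}, its $\mu$-block has the same determinant as that of $\cP^0$, up to a factor $1+O(e^{-\epsilon t/2})$. Such a factor lies in $1+\fm$.
\end{proof}

\subsection{Uniqueness}

\begin{prop}\label{prop:unique}
Let $(\rho,h)$ be a $\phi$-map. Every locally flat $\rho$-equivariant map $h':\Xt\to\cB(K)$ is equal to $h$.
\end{prop}

\begin{proof}
Take $V$ faithful. For $v\neq0$ put $\ell_v(x)=\log\|v\|_{h'(x)}-\log\|v\|_{h(x)}$, and let $D(x)=\max_v\ell_v(x)$. In a chart $(g,w)$ of $h$, the function $\ell_v$ is subharmonic whenever $v\in gV_\mu(K)$, because $\log\|v\|_{h(x)}$ is then harmonic. By \eqref{eq:norm}, $D$ is the maximum of finitely many of these functions. So $D$ is subharmonic. It is $\Gamma$-invariant, and hence constant. We must show that $D=0$.

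A chart identifies $\{\|v\|_{h(x)}\leq1\}/\{\|v\|_{h(x)}<1\}$ with $V(\kappa)$. Let $S_x\subset V(\kappa)$ be the subspace of classes of vectors with $\|v\|_{h'(x)}<e^D$. Write $h(x)=g'G(\cO)$ and $h'(x)=g'\tau^{-\theta}G(\cO)$ with $\theta\in\fa^+$. Then $D=\max_\mu\mu(\theta)$, and $S_x$ is a $G(\kappa)$-translate of $\bigoplus_{\mu(\theta)<D}V_\mu$. The stabilizer $Q$ of $S_x$ is thus a parabolic subgroup. Let $\chi$ be the character by which it acts on $\det(V(\kappa)/S_x)$. On a suitable maximal torus of $Q$, this character is $\sum_{\mu(\theta)=D}m_\mu\mu$, whose value on $\theta$ is a positive multiple of $D$. So it suffices to show that $\chi$ is trivial.

We claim that $S_x$ is $T$-invariant. Let $v=\sum v_\mu$, with $v_\mu\in gV_\mu(K)$, satisfy $\|v\|_{h(x)}\leq1$ and $\|v\|_{h'(x)}<e^D$. Suppose that the set $\Sigma$ of weights with $\|v_\mu\|_{h'(x)}=e^D$ is not empty. For $\mu\in\Sigma$, the subharmonic function $\ell_{v_\mu}$ attains its maximum $D$ at $x$, so it is constant. Therefore
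$$\|v_\mu\|_{h'(y)}=\exp\big(D-\mu(w(y)-w(x))\big)$$
for $y$ near $x$. There are points $y\to x$ at which these numbers are pairwise distinct, and they are larger than the norms of the remaining components. At these points $\|v\|_{h'(y)}$ is the largest of them, and tends to $e^D$. This contradicts the continuity of $h'$. So $\Sigma$ is empty, and the class of each $v_\mu$ lies in $S_x$, proving the claim.

Thus $T\subset Q$, and the restriction of $\chi$ to $T$ is
$$\chi_x=\sum_\mu\dim\big(V_\mu(\kappa)/(S_x\cap V_\mu(\kappa))\big)\,\mu.$$
For $v\in gV_\mu(K)$, either $\ell_v\equiv D$ or $\ell_v<D$ throughout a connected chart. So $\chi_x$ is constant in a chart. By Lemma \ref{lem:transition} it is the same in all charts for the same branch. The form $\chi_x(\lambda)$ is therefore single-valued on $X$, and irreducibility gives $\chi_x=0$. A character of the connected group $Q$ which is trivial on a maximal torus is trivial. Hence $D=0$. As the weights of $V$ sum to zero and span $\fa^*$, we get $\theta=0$.
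\end{proof}

\begin{lem}\label{lem:irred}
The representation $\rho$ of a $\phi$-map lies in no proper parabolic subgroup.
\end{lem}

\begin{proof}
Otherwise $\rho$ preserves a line $Kv$ in the orbit of the highest weight line of some nontrivial irreducible representation $V$. The function $u=\log\|v\|_{h(x)}$ is subharmonic and $du$ is $\Gamma$-invariant. So $\Delta u$ descends to a nonnegative measure on $X$ of total mass zero, and $u$ is harmonic. In a connected chart, $u$ is the maximum of the functions $\log\|v_\mu\|-\mu(w)$, where $v=g\sum v_\mu$. By the maximum principle it equals one of them, and the others are strictly smaller. Then $du=-\Re\mu(\lambda)$ is single-valued on $X$, so $\mu=0$. The line $Kv$ therefore reduces to a line of weight zero in the closed orbit of $\mathbb P(V(\kappa))$. But the $T$-fixed points of this orbit have extremal weights, which are nonzero.
\end{proof}

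By Richardson's theorem \cite{Ric}, if a representation over an algebraically closed field of characteristic zero lies in no proper parabolic subgroup, then its conjugacy class is a whole fiber of $\Hom(\Gamma,G)\to M$. To a representation over a valued field we attach the function
$$v_\rho:\Q[M]\to[-\infty,\infty),\qquad v_\rho(f)=\log|f(\rho)|.$$
Its \emph{trace field} is the field generated by the values $f(\rho)$.

\begin{cor}\label{cor:equiv}
Let $(\rho,h)$ be a $\phi$-map, and let $h'$ be a locally flat $\rho'$-equivariant map over another valued field. If $v_\rho=v_{\rho'}$, then $(\rho,h)$ and $(\rho',h')$ are conjugate over a common extension.
\end{cor}

\begin{proof}
The two trace fields are isometric, and we amalgamate along them by (V1). Then $\rho$ and $\rho'$ define the same point of $M$, so they are conjugate by Lemma \ref{lem:irred}. Now apply Proposition \ref{prop:unique}.
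\end{proof}

\subsection{Periods and the trace field}
The next proposition is the main step.

\begin{prop}\label{prop:descent}
Let $(\rho,h)$ be a $\phi$-map over $K$, and let $k\subset K$ be the algebraic closure of its trace field. Then every $\hol_\mu(c)$ is represented by an element of $k^\times$. In particular, every period of $\phi$ lies in $\log|k^\times|$.
\end{prop}

\begin{proof}
The map $\Hom(\Gamma,G)\to M$ is onto on $k$-points. By Lemma \ref{lem:irred}, we may therefore conjugate $\rho$ so that it takes values in $G(k)$.

Suppose that $\hol_\mu(c)$ is represented by $z\notin k^\times(1+\fm)$. There are two cases. Either $|z|\notin|k^\times|$, and then no power of $|z|$ lies in this divisible group. Or $z$ is a multiple, by an element of $k^\times$, of a unit whose residue is not in $\kappa_k$, and this residue is then transcendental over $\kappa_k$. In both cases
$$\Big|\sum a_jz^j\Big|=\max_j|a_j|\,|z|^j\qquad\text{for all }a_j\in k.$$
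Hence $z\mapsto2z$ defines an isometric automorphism of $k(z)$ over $k$. By (V1) there are a valued field $L$ and isometric embeddings $i_1,i_2:K\to L$ which agree on $k$ and satisfy $i_2(z)=2\,i_1(z)$.

The maps $i_1h$ and $i_2h$ are $\phi$-maps to $\cB(L)$ for the same representation. They are equal by Proposition \ref{prop:unique}, so they have the same abelian holonomy. This gives $2\in1+\fm$, which is absurd. The last statement follows from \eqref{eq:hol}, since the weights of a faithful representation span the characters over $\Q$.
\end{proof}

\subsection{Every $\phi$-map is a limit}
Let $\cV_\phi$ be the set of functions $v:\Q[M]\to[-\infty,\infty)$ for which there is a sequence $(\rho_k,t_k)$ tending to $\phi$ with $t_k^{-1}\log|f(\rho_k)|\to v(f)$ for all $f$. As $H$ is onto and $\Q[M]$ is countable, this set is not empty.

\begin{prop}\label{prop:all}
The map $(\rho,h)\mapsto v_\rho$ is a bijection from the equivalence classes of $\phi$-maps to $\cV_\phi$.
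\end{prop}

\begin{proof}
By Proposition \ref{prop:limit} and \eqref{eq:limit}, every element of $\cV_\phi$ comes from a $\phi$-map, which is unique up to equivalence by Corollary \ref{cor:equiv}. It remains to show that $v_\rho\in\cV_\phi$ for every $\phi$-map $(\rho,h)$.

Apply (V3) to $\Hom(\Gamma,G)$. We obtain complex representations $\rho_k$ with $t_k^{-1}\log|f(\rho_k)|\to v_\rho(f)$, whose generators have entries of size $e^{O(t_k)}$. The representations lying in proper parabolic subgroups form a closed subvariety defined over $\Q$ which does not contain $\rho$. So for large $k$ it does not contain $\rho_k$, and $\rho_k$ is reductive.

The generators move the base point of $G/G_c$ by $O(t_k)$, so there are $\rho_k$-equivariant maps of energy $O(t_k^2)$. The harmonic maps have no more energy, and hence $t_k^{-1}\cdot H(\rho_k)$ is bounded. Pass to a subsequence tending to some $\phi'$, and let $(\rho',h')$ be a limit. Then $h'$ is locally flat and $v_{\rho'}=v_\rho$. By Corollary \ref{cor:equiv} we may assume that $h'=h$.

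For nearby $x$ and $y$, the multiset $\{u_i(y)-u_i(x)\}$ is the relative position of two norms on $V$, and so depends only on the map. By Proposition \ref{prop:limit}, $\phi$ and $\phi'$ therefore have the same eigenvalues in every representation $V$. Hence $\phi'=\phi$.
\end{proof}

\section{Generic directions}

Let $\phi$ be generic, and let $\Lambda\subset\R$ be the $\Q$-span of its periods.

\begin{lem}\label{lem:rank}
Let $(\rho,h)$ be a $\phi$-map and let $k$ be the algebraic closure of its trace field. Then $\log|k^\times|=\Lambda$, the residue field of $k$ is algebraic over $\Q$, and $f(\rho)\neq0$ for every nonzero $f\in\Q[M]$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:descent}, $\Lambda\subset\log|k^\times|$. So (V2) gives
$$N\leq\dim_\Q\Lambda\leq\dim_\Q\log|k^\times|+\trdeg_\Q\kappa_k\leq\trdeg_\Q k\leq N.$$
Equality throughout gives the first two statements. The third follows because $M$ is irreducible of dimension $N=\trdeg_\Q k$.
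\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix a nonzero $f\in\Q[M]$. Let $U_\delta\subset\cA$ be the ball of radius $\delta$ about $\phi$, and consider
$$I_\delta=\big\{\,t^{-1}\log|f(s_tp)|\;:\;p\in H^{-1}(U_\delta),\ t>1/\delta\,\big\}\subset[-\infty,\infty].$$
As $H^{-1}(U_\delta)$ is connected, $I_\delta$ is an interval. The set $\{v(f):v\in\cV_\phi\}$ is the intersection of the closures of these nested intervals, so it is an interval too. By Proposition \ref{prop:all} and Lemma \ref{lem:rank} it is contained in the countable set $\Lambda$. Hence it is a single point.

So $\cV_\phi$ has exactly one element, and by Proposition \ref{prop:all} there is exactly one $\phi$-map $h_\phi$ up to equivalence. Every limit of a sequence tending to $\phi$ is equivalent to $h_\phi$. The ultralimit of the distances in \eqref{eq:limit} is therefore $d(h_\phi(x),h_\phi(y))$ for every ultrafilter, and the distances converge.
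\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Fix a faithful representation $V$. Choose weights $\mu_j$ and loops $c_j$ as in Lemma \ref{lem:finite} whose periods span $\Lambda$, and write $Z_j=Z_{\mu_j,c_j}$. Let $(\rho_\phi,h_\phi)$ be a limit of some sequence tending to $\phi$. By Lemma \ref{lem:rank} and \eqref{eq:hol}, there are integers $m\geq1$ and $n_j$ such that
$$f(\rho_\phi)^m\prod_j\hol_{\mu_j}(c_j)^{-n_j}$$
has absolute value $1$. By Proposition \ref{prop:descent}, this class is represented by an element of $k$. By Lemma \ref{lem:rank}, its residue is then a nonzero algebraic number. Let $q\in\Q[x]$ be its minimal polynomial. Since all $\phi$-maps are equivalent, the same $m$, $n_j$ and $q$ serve for every limit of every sequence tending to $\phi$.

For a complex representation $\rho$ with $t^{-1}\cdot H(\rho)$ near $\phi$, put
$$z(\rho)=f(\rho)^m\prod_jZ_j(\rho)^{-n_j}.$$
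We claim that there is $\delta>0$ such that
\begin{equation}\label{eq:root}
|q(z(\rho))|\leq e^{-\delta t}\qquad\text{whenever }t>1/\delta\text{ and }H(\rho)\in t\cdot U_\delta.
\end{equation}
If not, there is a sequence $(\rho_k,t_k)$ tending to $\phi$ with $|q(z(\rho_k))|>e^{-t_k/k}$. By Lemma \ref{lem:finite}, the sequence $z(\rho_k)$ defines a unit of $K_\omega$ whose residue is a root of $q$. So $q(z(\rho_k))$ defines an element of $\fm$, that is, $\lim_\omega t_k^{-1}\log|q(z(\rho_k))|<0$. This is a contradiction.

The roots of $q$ are simple and nonzero. By \eqref{eq:root}, $\log|z(\rho)|$ therefore lies within $O(e^{-\delta t})$ of a fixed finite set. By Lemma \ref{lem:finite}, the same holds, with a smaller exponent, for
$$m\log|f(\rho)|+\sum_jn_jm_{\mu_j}\Re\oint_{c_j}\mu_j(\lambda_\rho).$$
This function of $\rho=s_tp$ is continuous on the connected set $H^{-1}(U_\delta)\times(t_0,\infty)$. For large $t_0$ it stays near a single point of the finite set. Dividing by $m$ gives the theorem.
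\end{proof}

\begin{rem}
Some hypothesis on $\phi$ is needed. Let $G=\SL(n,\C)$ and let $\gamma$ be a nonseparating simple closed curve. The hypersurface $\{\tr\rho(\gamma)=0\}$ in $M$ is not empty, and so is not compact. It therefore contains a sequence tending to some $\phi\neq0$. The Hitchin representations over the same points of $\cA$ satisfy $|\tr\rho(\gamma)|\geq n$, since their eigenvalues are real and of one sign. So the conclusion of Theorem \ref{thm:A} fails at $\phi$.
\end{rem}

\section{Smooth cameral covers}

In this section we prove Theorem \ref{thm:C}. Fix $\phi\in\cA^\circ$, and let $U_r$ be the ball of radius $r$ about $\phi$, where $r\leq r_0$ and $\overline{U_{r_0}}\subset\cA^\circ$. Put
$$M_t(r)=H^{-1}(t\cdot U_r)=s_t(M_1(r)).$$
The volume form of the hyperk\"ahler metric is a constant multiple of $\Omega^{N/2}\wedge\overline\Omega{}^{N/2}$, so that $s_t^*\vol=t^N\vol$. Its pushforward $\nu=H_*\vol$ is a smooth positive measure on $\cA^\circ$.

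\subsection{The shape of the moduli space at infinity}
We first show that $M_t(r)$ is comparable to a metric ball. Estimates of this kind are familiar for collapsing Calabi--Yau metrics; compare \cite{GTZ}.

\begin{lem}\label{lem:balls}
There is a constant $C$ such that for $r\leq r_0$, $t\geq1/r$ and $p\in H^{-1}(t\cdot\phi)$,
$$B(p,rt/C)\subset M_t(r)\subset B(p,Crt).$$
\end{lem}

\begin{proof}
A unit tangent vector to $M_t(r_0)$ is represented by a variation with $\|\dot\Phi\|_{L^2}\leq C$. As $|\Phi|=O(t)$, it changes an invariant polynomial of degree $d_j$ by $O(t^{d_j-1})$ in $L^2$. So the differential of $t^{-1}\cdot H$ has norm at most $C/t$ on $M_t(r_0)$. This gives the first inclusion.

For the second, pull the metric back by $s_t$ to a metric $g_t$ on $M_1(r_0)$. Its holomorphic symplectic form is $t\Omega$, and $|dH|_{g_t}\leq C/t$. Let $\xi$ be a linear function on $\cA$. The Hamiltonian vector field of $\xi\circ H$ for $t\Omega$ has $g_t$-norm at most $C|\xi|/t$, so the one for $\Omega$ has $g_t$-norm at most $C|\xi|$. The latter fields do not depend on $t$, and they span the tangent spaces of the fibers. Hence the fibers of $H$ have bounded $g_t$-diameter.

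Let $\eta$ be a unit tangent vector to $U_{r_0}$, let $F$ be the fiber over its base point, and let $\tilde\eta$ be its lift orthogonal to $F$ for $g_t$. Because $F$ is Lagrangian, the holomorphic $1$-form $\alpha=\Omega(\tilde\eta,\cdot)|_F$ does not depend on $t$, and $|\tilde\eta|_{g_t}$ is a constant multiple of $t|\alpha|_{g_t}$. The volume of $F$ and the integral $\int_F|\alpha|^2$ depend only on the K\"ahler class of $F$. This class does not depend on $t$, since $s_t$ is isotopic to the identity. So the mean of $|\tilde\eta|^2_{g_t}$ over $F$ is at most $Ct^2$.

The fibers are complex, so their orthogonal complements for $g_t$ and for the closed form $s_t^*\omega_I$ agree. Transport along orthogonal lifts therefore preserves the K\"ahler forms of the fibers, and hence their volume forms. It follows that the lifts of a segment of length at most $r$ have mean length at most $Crt$. So any fiber over $U_r$ is within $Crt$ of the fiber over $\phi$. The fibers have bounded diameter and $rt\geq1$, so the second inclusion follows.
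\end{proof}

\subsection{The maximal limit}
We use Moser's weak Harnack inequality in the following form \cite{SC}. There are $C,q>0$, depending only on the dimension, with this property. If a ball $B(p,5R)$ is relatively compact in a Ricci-flat manifold and $w\geq0$ is superharmonic on it, then
\begin{equation}\label{eq:harnack}
\frac1{\vol B(p,R)}\int_{B(p,R)}w^q\leq C\Big(\inf_{B(p,R)}w\Big)^q.
\end{equation}

For generic $\psi$, let $v_\psi$ be the only element of $\cV_\psi$. For nonzero $f\in\Q[M]$ define
$$m_f(r)=\limsup_{t\to\infty}\ t^{-1}\sup_{M_t(r)}\log|f|,\qquad \bar v(f)=\lim_{r\to0}m_f(r).$$
The number $m_f(r)$ is finite, increases with $r$, and is at least $v_\psi(f)$ for all generic $\psi\in U_r$.

\begin{prop}\label{prop:approx}
As $r\to0$, the function $\psi\mapsto v_\psi(f)$ on $U_r$ tends to $\bar v(f)$ in measure. That is, for each neighborhood of $\bar v(f)$ in $[-\infty,\infty)$, the proportion of $\psi\in U_r$ with $v_\psi(f)$ outside it tends to zero.
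\end{prop}

\begin{proof}
If $\bar v(f)=-\infty$, this follows from $v_\psi(f)\leq m_f(r)$. So assume that $\bar v(f)$ is finite. With the constant of Lemma \ref{lem:balls}, put $R=Crt$ and $r'=5C^2r$, where $r$ is small. Then
$$M_t(r)\subset B(p,R)\subset B(p,5R)\subset M_t(r').$$
The last set is relatively compact in $M^\circ$, and its volume is at most a constant times that of $M_t(r)$.

Fix $\delta>0$. As $f$ is holomorphic for the K\"ahler structure $J$, the function
$$w=(m_f(r')+\delta)\,t-\log|f|$$
is superharmonic. It is nonnegative on $M_t(r')$ for large $t$. Along some sequence $t\to\infty$, its infimum on $M_t(r)$ is at most $(m_f(r')-m_f(r)+2\delta)\,t$. Apply \eqref{eq:harnack} and pull back by $s_t$. We find that the mean over $M_1(r)$ of $(w\circ s_t/t)^q$ is at most $C(m_f(r')-m_f(r)+2\delta)^q$.

At every point over a generic $\psi$, hence almost everywhere, $w\circ s_t/t$ converges to $m_f(r')+\delta-v_\psi(f)$. Apply Fatou's lemma and let $\delta\to0$. This gives
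$$\frac1{\nu(U_r)}\int_{U_r}\big(m_f(r')-v_\psi(f)\big)^q\,d\nu(\psi)\leq C\big(m_f(r')-m_f(r)\big)^q.$$
Both $m_f(r)$ and $m_f(r')$ tend to $\bar v(f)$ as $r\to0$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Proposition \ref{prop:approx} applies to any finite number of functions at once, and $\Q[M]$ is countable. So there are generic points $\psi_j\to\phi$ with $v_{\psi_j}(f)\to\bar v(f)$ for every nonzero $f$. Choose $p_j\in H^{-1}(\psi_j)$, and let $t_j\to\infty$ fast enough. Then $(s_{t_j}p_j,t_j)$ tends to $\phi$, and $t_j^{-1}\log|f(s_{t_j}p_j)|\to\bar v(f)$ for every such $f$. Hence $\bar v\in\cV_\phi$.

By Proposition \ref{prop:all}, $\bar v=v_{\rho_\phi}$ for a $\phi$-map which is unique up to equivalence. By the definition of $\bar v$, every sequence tending to $\phi$ satisfies $\limsup t_k^{-1}\log|f(\rho_k)|\leq\bar v(f)$. By Proposition \ref{prop:all} again, $v_\rho\leq\bar v$ for every $\phi$-map $(\rho,h)$.
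\end{proof}

\section{Applications}\label{sec:app}

\subsection{Compactification of the character variety}
Let $L(\gamma)\in\fa^+$ denote the Jordan projection of $\gamma\in G(\C)$, or the translation vector of $\gamma\in G(K)$. If $V$ is irreducible with highest weight $\mu$, then $\mu(L(\gamma))$ is the logarithm of the spectral radius of $\gamma$ on $V$. It equals
$$\max_{j\geq1}\ \tfrac1j\log\big|\tr(\gamma\mid\textstyle\bigwedge^jV)\big|,$$
exactly over $K$, and up to a bounded error over $\C$. Theorem \ref{thm:C} therefore says that
$$\mu(L(\rho(\gamma)))\leq\mu(L(\rho_\phi(\gamma)))$$
for every $\phi$-map, every $\gamma\in\Gamma$ and every dominant $\mu$. Parreau's compactification \cite{Par12} is the closure of $M$ in the space of projectivized length spectra $\gamma\mapsto L(\rho(\gamma))$.

\begin{cor}
Let $\phi$ be generic. All sequences tending to $\phi$ converge to the same point $[L\circ\rho_\phi]$ of Parreau's boundary. This point lies in the closure of the Hitchin component of the split real form of $G$, and each $\mu(L(\rho_\phi(\gamma)))$ is a rational combination of periods of $\phi$.
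\end{cor}

\begin{proof}
By the formula above, $t_k^{-1}L(\rho_k(\gamma))\to L(\rho_\phi(\gamma))$, and the coordinates of the limit lie in $\Lambda$ by Lemma \ref{lem:rank}. If all these vectors vanished, $\rho_\phi$ would fix a point of the asymptotic cone $\cB(K_\omega)$, by \cite{Par03,Par12}. The constant map to this point would be locally flat, contradicting Proposition \ref{prop:unique}. Finally, the Hitchin section \cite{Hit3} contains a sequence tending to $\phi$.
\end{proof}

So in almost every direction, complex representations degenerate exactly as Hitchin representations do. For $G=\SL(2,\C)\times\SL(2,\C)$, the minimal surfaces of \cite{Ouy} correspond to $\phi=(q,-q)$. The periods of $\phi$ are the real and imaginary parts of the periods of $\sqrt q$, so $\phi$ is generic for almost every pair $(X,q)$. In this case $h_\phi$ is the map onto the core of the two trees.

\subsection{The Riemann--Hilbert WKB problem}
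Let $G=\SL(n,\C)$. Consider a holomorphic $G$-bundle on $X$ with a holomorphic connection $\nabla_0$ and a Higgs field $\Phi$ with spectral data $\phi$. Let $\rho_t$ be the monodromy of $\nabla_0+t\Phi$. A fixed Hermitian metric of determinant one defines $\rho_t$-equivariant maps $h_t:\Xt\to G/G_c$. The vector $d(h_t(x),h_t(y))$ records the singular values of parallel transport from $x$ to $y$.

\begin{cor}
If $\phi$ is generic, then as $t\to\infty$,
$$t^{-1}\log|f(\rho_t)|\to\log|f(\rho_\phi)|\qquad\text{and}\qquad t^{-1}d(h_t(x),h_t(y))\to d(h_\phi(x),h_\phi(y))$$
for all $f\in\Q[M]$ and $x,y\in\Xt$. In particular, these exponents are those of the Hitchin WKB problem, and they depend neither on the bundle nor on $\nabla_0$.
\end{cor}

\begin{proof}
The maps $h_t$ are $O(t)$-Lipschitz, so they have limits as in Section \ref{sec:limits}. By Theorem \ref{thm:B} it suffices to know that every limit is a $\phi$-map. This is proved in \cite{KNPS1}, and we include the argument.

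On a small disk of radius $r$ away from the discriminant, choose a frame in which $\Phi=A\,dz$ with $A$ diagonal. Flat sections solve $s'=-(tA+B)s$, where $B$ is holomorphic and independent of $t$. We look for a gauge transformation $1+Y$, with $Y$ off-diagonal, which carries this system to a diagonal one $\sigma'=-(tA+B_0)\sigma$. The conditions are
$$B_0=\big(B(1+Y)\big)^{\mathrm{diag}},\qquad Y'+t[A,Y]=YB_0-\big(B(1+Y)\big)^{\mathrm{off}}.$$
The $(i,j)$ entry of the second equation has the form $y'+t\zeta'y=F$, with $\zeta'=A_i-A_j$. For small $r$, the disk is convex in the coordinate $\zeta$. Take the solution which vanishes where $\Re\zeta$ is smallest. Integrating along segments in this coordinate gives $\sup|y|\leq Cr\sup|F|$, uniformly in $t>0$.

For small $r$ the contraction principle then gives a solution with $Y$ small and $B_0$ bounded. We obtain a uniformly independent flat frame whose vectors have norms $\exp(-t\Re\int A_i\,dz+O(1))$. After rescaling it to have determinant one, this frame defines a chart of the limit.
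\end{proof}

\end{document}
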